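# Pach's animal problem outside every computable box

Claude

*Autonomous unpublished manuscript*

**Abstract.** An animal is a union of grid cubes in $\mathbb R^3$ homeomorphic to a ball. A move adds or removes one cube so that the result is again an animal. Tancer constructed an animal that admits no move inside its bounding box, and asked whether the space needed to transform one animal to another has a computable bound. We show that it does not: for a certain fixed animal, it is undecidable which animals can be reached from it. This animal also cannot be transformed to a single cube, however much space is used.

## 1 Introduction

**Transforming animals.** An *animal* is a finite union of cubes of the unit grid in $\mathbb R^3$ that is homeomorphic to a 3-ball. A *move* adds or removes one cube, subject to the result being an animal. We say that $A$ can be *transformed* to $B$ if some sequence of moves leads from $A$ to $B$. Pach's animal problem, recorded by O'Rourke [9], is the question whether all animals can be transformed to a single cube.

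Examples of Furch [3], Bing [1] and Shermer [10] show that removals do not suffice. Dumitrescu and Hilscher [2] showed that additions need not lead to the bounding box. Nakamura [8] announced a positive answer, but Tancer [11] described gaps in the argument.

**How much space is needed?** The closest earlier result is Tancer's theorem [11] that some animal admits no move inside its bounding box. He expects that this animal can be reduced if more room is allowed. He also asks whether the room needed to transform one animal to another, when this is possible, can be bounded computably. We remove the restriction to the bounding box and answer his question.

**Theorem 1.** *There is an animal $A$ such that no algorithm decides, given an animal $B$, whether $A$ can be transformed to $B$. Moreover, $A$ cannot be transformed to a single cube.*

A computable bound on the space would allow an exhaustive search, so we obtain the following.

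**Corollary 2.** *There is no computable function $s$ such that, whenever one animal in $[-n,n]^3$ can be transformed to another one in $[-n,n]^3$, this can be done within $[-s(n),s(n)]^3$.*

We do not settle whether it is decidable that a given animal can be transformed to a single cube.

Several ideas come from earlier work. Knotted spanning arcs go back to Furch and Bing. Local patterns that block flips appear in [8, 11]. Transmitting signals by sliding blocks is familiar from Hearn and Demaine [5]. Nabutovsky [7] linked thick embeddings to non-computability in higher dimensions. Our source of undecidability is Mihailova's theorem [6]: if $F_2=\langle a,b\rangle$ is free, then some finitely generated subgroup $H\le F_2\times F_2$ has an undecidable membership problem. We fix such an $H$.

## 2 Sketch of the construction

**Cubes that never change.** We first build a finite gadget with a set of cubes that block each other, so that none of them can be the first to change. This allows us to pin an animal to the grid at chosen places.

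**Thick ropes.** A family of $r$ nested long spheres behaves like an elastic rope of radius $r$. It cannot pass between two nearby pins, and two ropes cannot squeeze each other. We arrange pins along the walls of a planar sliding-block puzzle. Each piece of the puzzle is a rope that crosses the plane.

**Memory.** Two pieces can run around fixed pillars. The puzzle couples them so that the pairs of words they can trace in $F_2$ are exactly the elements of $H$. Their ropes record these words by winding around the ropes of the pillars, in the unlimited space above and below the plane.

For each $g\in F_2\times F_2$ we thus get an animal $B_g$ in which $g$ is recorded. We prove that $A$ can be transformed to $B_g$ if and only if $g\in H$.

## 3 Full construction

We work in the PL category. We name a cube by its centre, which we take in $\mathbb Z^3$, and we use the $\ell_\infty$-distance. The set of cubes within distance $k$ of $X$ is denoted $N_k(X)$. Cubes of the set under construction are *black*, the others are *white*, and a move *flips* a cube.

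Our sets will be bounded by disjoint 2-spheres. A *tube* is a thin neighbourhood of an arc that joins two of these spheres and otherwise avoids them. Reversing its colour merges the two spheres into one. The tube is *knotted* if its arc contains a trefoil tied in a small ball that meets nothing else. Once a single sphere remains, the black set is a ball by Alexander's theorem.

### 3.1 Jaws and plugs

**Spines.** A *spine* is a white set lying in the layers $y=-j$, where $0\le j\le 2n$. It is determined by points $c_0,\dots,c_{2n-1}$ of the $(x,z)$-plane. The step $c_j-c_{j-1}$ is $\pm(1,0)$ for odd $j$ and $\pm(0,1)$ for even $j$. Up to $c_{10}$ the sequence repeats
$$(0,0),\quad(-1,0),\quad(-1,1),\quad(0,1).$$
A *ray* is a half-line of cubes in direction $+z$. For $3\le j\le 2n-3$, the spine consists in layer $j$ of a row and the rays from its two ends. The row is

- $[u-2,u+3]\times\{h\}$ if $j$ is odd and $\{c_{j-1},c_j\}=\{u,u+1\}\times\{h\}$;
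- $[u-5,u]\times\{h-2\}$ if $j$ is even and $\{c_{j-1},c_j\}=\{u\}\times\{h,h+1\}$.

Layer 0 contains the ray from $(0,0)$. Layer 1 contains the row $[-3,0]\times\{0\}$ and the ray from $(-3,0)$. Layer 2 contains the ray from $(-1,0)$. The other end of the spine satisfies the same description in its own local coordinates.

**The frame.** We place twelve spines along the edges of a box. Let $L$ be a large odd number and let $\pi(x,y,z)=(z,x,y)$. For $\sigma\in\{\pm1\}^3$ put
$$o_\sigma=\bigl(15\sigma_1+[\sigma_3<0],\ L\sigma_2+[\sigma_1<0],\ 15\sigma_3+[\sigma_2<0]\bigr),$$
where a bracket is $1$ if its condition holds and $0$ otherwise. Three ends meet at the corner $\sigma$. Their local coordinates are given by
$$p\mapsto o_\sigma+\operatorname{diag}(\sigma)\,\pi^i\bigl(p+(0,1,4)\bigr),\qquad i=0,1,2.$$
In the coordinates of one of these ends, the other two are its images under
$$\rho(x,y,z)=(z+4,\,x-1,\,y-3)\qquad\text{and}\qquad\rho^2(x,y,z)=(y+1,\,z+3,\,x-4).$$

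The two ends on an edge are $2n$ layers apart, where $n=16$ or $n=L+1$ is even. Their local $x$-coordinates agree and their local $z$-coordinates differ by one. We join them by alternating the signs of the $x$-steps, and alternating the signs of the $z$-steps with one exception in the middle.

One spine is special, namely the one parallel to the $y$-axis with $\sigma_1=\sigma_3=1$. In its middle part, the $x$-coordinate of $c_j$ climbs to a large value $\beta$, steps to $\beta-1$ and back to $\beta$, and descends again. We take $L\gg\beta$. Choose an odd $j^*$ so that the layers $j^*-1$, $j^*+1$, $j^*+3$ have $u=\beta,\ \beta-1,\ \beta$, respectively. Let $h^*$ be the height of the row in layer $j^*$. In local coordinates, put
$$f_k=(\beta+2+k,\,-j^*,\,h^*),\qquad k\ge 0.$$
Thus $f_0$ is an end of that row.

**Sleeves.** Let $w=\beta+2$ for the special spine and $w=2$ for the others. The *territory* of a spine is the union, over both ends, of the following boxes, each restricted to $y\ge -n$.

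| | $R_1$ | $R_2$ | $R_3$ | $R_4$ | $R_5$ | $R_6$ | $R_7$ |
|---|---|---|---|---|---|---|---|
| $x\in$ | $\{0\}$ | $[-6,0]$ | $[-6,2]$ | $[-6,0]$ | $[-6,2]$ | $[-6,w]$ | $[-6,w]$ |
| $y\le$ | $0$ | $-1$ | $-3$ | $-4$ | $-5$ | $-11$ | $0$ |
| $z\ge$ | $0$ | $0$ | $1$ | $-2$ | $0$ | $-3$ | $2$ |

The territory contains the spine. The *sleeve* is $N_1$ of the territory. We colour it black, except for the spine.

Above the level $z=5$, a sleeve is a rectangular prism pierced by rays at mutual distance at least 2. We call this a *cable*. A cable can turn through a right angle: its rays become nested L-shapes and keep their distances.

Two cables point in the global direction $+x$. We turn them at once in the directions $\pm y$, away from the frame. Their size does not depend on $\beta$ or $L$. So for large $\beta$, all sleeves now lie in the half-space $x\le x(f_1)$.

Far from the frame, this half-space contains only twelve disjoint prisms. By further turns we lead them into an octant
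$$O=\{x<-X,\ y>Y,\ z>Y\},$$
which each of them meets in one straight piece. Here $X$ and $Y$ are half-integers exceeding the size of the frame. We end the cables in $O$, each ray stopping before its sleeve does.

**Shells and tubes.** Let $m-1$ be the number of rays. Take a box $C_0$ that contains all sleeves and has $f_1$ in its last layer in direction $+x$. Put $C_k=N_k(C_0)$, and colour the *shells* $C_{2i}\setminus C_{2i-1}$ black for $1\le i\le m$.

The white regions outside the sleeves are the *chambers* $G_0,\dots,G_m$, numbered from the inside. The cubes $f_0,\dots,f_{2m+2}$ alternate in colour, and $f_{2i+2}\in G_i$.

Inside $O$ we add knotted tubes in two rounds.

1. Black tubes join every sleeve to the first shell, and every shell to the next one. The black part of $O$ is now connected.
2. White tubes join the ends of the rays bijectively to $G_1,\dots,G_{m-1}$. Further white tubes join $G_m$ to $G_0$ and to one of the chambers of each spine.

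Finally, choose a chamber $G^*$ among $G_1,\dots,G_{m-1}$ that is joined only to its ray. From it, dig a blind white tunnel ending just under the outer surface. The end of this tunnel is the *socket*.

All of this can be done with rational boxes. We then stretch the half-axes $x<-X$, $y>Y$ and $z>Y$ by a large integer factor. This turns the black set into a union of grid cubes, and it fixes the frame and the cubes $f_k$.

The result is a *jaw*. We call $f_{2m+2}$ its *tip*. The tip is white, and the whole jaw lies behind its layer. A *plug* consists of two jaws that face each other, have the same tip, and are joined by a knotted tube. Jaws and plugs may be rotated and may have their colours exchanged.

### 3.2 The puzzle

**Tracks.** We use two *tracks* of unit cells in the plane, far from each other. Each consists of a horizontal *rail*, two U-shaped *bypasses* hanging from its middle part, and many vertical *spurs*. The spurs hang from the rail to the left and to the right of the bypasses.

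A walk in a track reads a word in $F_2$. It reads $a$ when it traverses the bottom of the first bypass to the right, and $a^{-1}$ when it traverses it to the left. The second bypass gives $b^{\pm1}$ in the same way.

We partition each track into straight *zones*:

- the spurs;
- the three sides of each bypass, the corners belonging to the bottom;
- the two *top* pieces of the rail, each strictly between the ends of a bypass;
- the three remaining pieces of the rail.

All zones are long, and the spurs and bypasses are far apart.

**Allowed pairs.** To each spur $u$ we assign a tree $\Theta_u$ in the *other* track. It consists of the three non-top pieces of the rail, of either the bypass or its top piece for each bypass, and of some spurs.

Fix spurs $v_0$ and $u_0$ on the left of the first and the second track. For each generator $(h',h'')$ of $H$, choose a large even $\ell$ and new spurs $v_1,\dots,v_{\ell-1}$ and $u_1,\dots,u_{\ell-1}$. They lie on the right for odd indices and on the left for even ones. Put $v_\ell=v_0$ and $u_\ell=u_0$. For $1\le j\le\ell$, include $v_{j-1},v_j$ in $\Theta_{u_{j-1}}$, and include $u_{j-1},u_j$ in $\Theta_{v_j}$.

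The trees $\Theta_{u_0}$ and $\Theta_{v_0}$ use no bypass. In the other trees we choose the bypasses so that the walk $v_0,v_1,\dots,v_\ell$ through these trees reads $h'$, and the walk $u_0,u_1,\dots,u_\ell$ reads $h''$. This is possible because an inner step can read either nothing or one letter, positive for odd $j$ and negative for even $j$.

Note that $v\subset\Theta_u$ if and only if $u\subset\Theta_v$. A pair of zones, one from each track, is *allowed* if one of them is a spur whose tree contains the other.

**Pieces.** The pieces are squares with integer sides. There is a *runner* of side 1 on each track. Every other piece has a *footprint*, the region in which it is meant to move. Its *kernel* consists of the cells that it covers in all its positions there.

- A *pillar* has side 2 and a $2\times2$ footprint. There is one deep inside each region enclosed by a bypass and the rail.
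- Each zone of length $k$ has a *door* of side $k$, with a $(k+1)\times k$ footprint. One end row of the footprint is the zone, and the other is the *back row*. The door lies above the rail, outside the bypass, or beside the spur. It is *closed* if it covers the zone, and *open* otherwise.
- A *link* has side $k\in\{2,3\}$ and a $(k+1)\times k$ footprint.
- A *hub* has side 3 and a $4\times4$ footprint.

For each pair of zones that is not allowed, we join the back rows of the two doors by a *wire*. Wires follow axis-parallel paths that avoid the tracks and doors. They are well separated except at transversal crossings.

A straight part of a wire is a chain of links. Consecutive footprints overlap in an end row, the shorter row being contained in the longer one. The first and the last link have side 2, and one link of side 3 adjusts the parity of the length. The end row of the chain lies in the back row of a door, or consists of the two middle cells of a side of a hub.

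There is a hub at every crossing and at every turn. At a turn we delete one corner cell from its footprint, so that a hub pushed away from one link must move towards the other. For links on the left and on the top, this is the bottom right corner.

Let $Q$ be a rectangle containing everything. A unit segment in $Q$ is a *wall* unless the cells on its two sides lie in a common footprint or are consecutive on a track. A *play* is a sequence of unit slides in which pieces do not overlap or cross walls.

In the *home position* the runners are in $v_0$ and $u_0$, and only the doors of these two zones are open. Every wire is shifted fully to one end, away from its open door if it has one.

### 3.3 The animals $A$ and $B_g$

We scale the puzzle by a large integer $\Lambda$ and put it in the plane $z=0$. From now on, "constant" and $O(1)$ mean independent of $\Lambda$ and $g$. We take our constants large compared with the size of a plug.

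**Squares.** A piece of side $k$ is represented by a concentric square of side $k\Lambda-O(1)$. Along all walls we place *posts*, which are squares of constant size at constant spacing. We leave margins so that during every play the squares are at least 10 apart, with room for a plug beside each post.

Each square has a *twin* of the same size outside $Q$. The twins of the two runners lie at constant distance from $Q$. All other twins lie far from $Q$, and all twins lie far from each other. Together with the home position, this gives the *home placement*. In the *top placement*, each square is in one row with its twin, and different rows are far apart.

Let $\mathcal C$ be the space of placements of all these squares in the plane with gaps at least 10. We compare it with the space of placements of their centres as distinct points. Dilating by a large factor shows two things:

- every path of points with ends in $\mathcal C$ is homotopic to a path in $\mathcal C$;
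- paths in $\mathcal C$ that are homotopic as paths of points are homotopic in $\mathcal C$.

Thus we may specify paths in $\mathcal C$ by moving points.

**Ropes.** Let $\gamma$ be a path in $\mathcal C$ from the top placement to a placement arising in a play. Sample it so finely that no coordinate varies by $1/2$ between consecutive samples. Round the samples to integers, obtaining $\gamma_n,\dots,\gamma_0$ with $\gamma_0$ the last one.

Cut space into horizontal *sections* of a fixed height, much larger than all the squares. Section 0 is centred at $z=0$. For each square, put in the sections $\pm i$ a vertical box of constant width, centred at its position in $\gamma_i$. Make these boxes slightly taller than the sections, so that they overlap and form a column.

Join this column to the column of the twin by horizontal bars of the same width at the top and at the bottom. Then cut a gap around $z=0$ in the column of the twin. The resulting ball $K$ is the *core*.

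The *rope* consists of the nested balls
$$N_{r-1}(K)\supset\dots\supset N_1(K)\supset K,$$
where $r$ is chosen so that the outer ball is as wide as the square. Thus $r=k\Lambda/2-O(1)$ for a piece of side $k$, and we take $r=1$ for a post. The gap is chosen so that the two ends of the outer ball are at constant distance.

The *depth* of a cube is the number of these balls that contain it. Cubes of odd depth are black. We number the spheres of a rope $1,\dots,r$ from the outside.

**Fastening the ropes.** The following additions all lie well inside section 0.

1. *Pins.* Beside each post, at height 0, put a plug and join it to the post by a tube.
2. *Bolts.* At each end of the rope of a piece, the vertical axis passes through $r+1$ consecutive cubes of depths $r,r-1,\dots,0$. Put one jaw inside the core, with the first of these cubes as its tip. Put another jaw outside the rope, with the last of them as its tip. Join each jaw by a knotted tube to the sphere that it faces.
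3. *Valves.* Far from the plane $z=0$, give the rope of each piece a horizontal branch on the column of its twin, away from everything else. At the end of the branch, pull consecutive spheres apart to make room in every depth. For each $1\le d<r$, put a plug in depth $d-1$ and join it to sphere $d$ by a thick tube that covers one of its sockets. From this socket, drill a tube through the thick tube and through depth $d$ to sphere $d+1$, knotted in depth $d$.
4. Join the outer spheres of all ropes in a tree by tubes, running between the columns of the twins and outside $Q$.

Call the resulting black set $X(\gamma)$.

**The two paths.** For $i=1,2$, fix a path $\tau_i$ from the centre of the twin of runner $i$ to the home centre of that runner. It goes straight to $Q$, then stays in $Q$ and away from the pillars, and it misses all other centres.

Choose a path $\delta$ from the top placement to the home placement as follows. Each runner stays next to its twin until the very end, when it travels along $\tau_i$.

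For $g=(g_1,g_2)\in F_2\times F_2$, let $\beta_g$ be the loop of points in which runner $i$ walks through its track reading $g_i$, while all other points rest. We define
$$A=X(\delta),\qquad B_g=X(\delta\beta_g).$$
The set $B_g$ can be computed from $g$.

## 4 Correctness of the construction

### 4.1 $A$ and $B_g$ are animals

**Lemma 3.** *Any two territories are at distance at least 4.*

*Proof.* Territories on disjoint edges of the frame lie on opposite sides of a coordinate plane, at distance at least 8 from it.

For adjacent edges, let $p=(x,y,z)$ and $p'=(x',y',z')$ be cubes of the two territories, each in its own local coordinates. By symmetry we may suppose that $\|\rho p'-p\|\le3$. Then
$$x\ge z'+1,\qquad y\ge x'-4,\qquad y'\ge z.$$
Every cube of a territory satisfies $x\ge-6$, $y\le0$ and $z\ge-4$. Hence $y\ge-10$ and $y'\ge-4$, so both cubes lie in boxes of the near ends other than $R_6$.

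This gives $y'\ge z\ge-2$, so $p'\in R_1\cup R_2\cup R_7$ and $z'\ge0$. Now $x\ge1$ and $z\le y'\le 0$, which forces $p\in R_5$. Therefore $z=y'=0$ and $x'\le y+4\le-1$. So $p'\in R_7$, and $x\ge z'+1\ge3$. This contradicts $p\in R_5$. ∎

Thus the sleeves are disjoint. Each is a union of boxes with a common interior point, continued by a cable, and so it is a ball.

Each layer of a spine is a ball. Consecutive layers meet in exactly one square, the one at $c_j$. So a spine is a ball in the interior of its sleeve.

The tubes of Section 3.1 join all boundary spheres in the pattern of a tree. Hence a jaw is an animal, and so is a plug. In Section 3.3, the tubes again join the spheres of the ropes, jaws and plugs in a tree. Hence $X(\gamma)$ is an animal.

### 4.2 Additions and removals

We use the following fact [11, Lemma 3]. If a move flips $p$, then $p$ meets the union of the other black cubes and the union of the other white cubes in two complementary disks. So the move replaces one disk of the boundary sphere $\Sigma$ by the other.

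Let $F$ be a set of cubes. A *gate* is a pair of cubes of $F$ of the same colour that share a square, such that each of the four edges of this square lies in a cube of $F$ of the other colour. A cube $p\in F$ is *guarded* if one of the following holds.

- **(S)** There is a $2\times2\times1$ box of cubes of $F$ containing $p$, in which only the cube opposite to $p$ has a colour different from $p$.
- **(G)** The cube $p$ forms a gate with a cube $q$. Moreover, a path of face-adjacent cubes of the same colour, avoiding $q$, leads from $p$ to another cube of $F$.
- **(K)** The cube $p$ touches cubes of $F$ of the other colour at two points $\alpha\ne\alpha'$. The arc from $\alpha$ through the centre of $p$ to $\alpha'$, closed up by an arc in $\Sigma$, is a nontrivial knot.

The knot type in (K) does not depend on the closing arc, since arcs in a sphere with the same ends are isotopic. Condition (K) holds whenever $\alpha$ and $\alpha'$ lie on two spheres that were joined by knotted tubes in the region containing $p$. Indeed, closing up along these tubes, and avoiding the feet of later tubes, gives a knot with a trefoil summand.

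**Lemma 4.** *If every cube of $F$ is guarded in an animal, then no sequence of moves flips a cube of $F$.*

*Proof.* For each colour, consider the graph of face-adjacent cubes of that colour. In an animal both graphs are connected.

A gate is a bridge of its graph. Otherwise some cycle would link the boundary of the gate's square once. This is impossible, because one of the two curves lies in the ball and the other lies outside its interior.

Moves outside $F$ preserve all three conditions. For (S) this is clear. For (G), adding or deleting a vertex does not change on which side of the bridge the cubes of $F$ lie. For (K), the spheres before and after the move have a disk in common. This disk contains $\alpha$ and $\alpha'$, and we can take the closing arc in it.

It remains to see that a guarded cube $p$ cannot be flipped. In case (S), the colours would alternate around an edge, so we would not have a manifold. In case (G), the graph would become disconnected. In case (K), both points would lie in the disk $\partial p\cap\Sigma$. The knot closed up in this disk bounds a cone from the centre of $p$, so it would be trivial. ∎

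**Lemma 5.** *For a jaw, there is a finite set $F$ containing $f_0,\dots,f_{2m+2}$ in which every cube except the tip is guarded.*

*Proof.* We describe $F$ in stages, in local coordinates.

*Crossings.* For each spine and each $2\le j\le 2n-3$, include the 18 cubes of layers $j$ and $j+1$ at the positions $c_j+\{-1,0,1\}^2$.

Write $c=c_j$. Let $i$ be one of the two layers and $i'$ the other. Let $e$ and $e'$ be the directions in which the spine passes through $c$ in layers $i$ and $i'$. Among the nine cubes in layer $i$, exactly those at $c$ and $c\pm e$ are white. Each corner cube $c\pm e\pm e'$ of layer $i$ is guarded by (S), the opposite cube being $c\pm e'$ in layer $i'$.

Suppose that $3\le i\le 2n-3$. Then layer $i$ takes part in a second crossing, at a position $c+t$ with $t=\pm e$, with its other neighbouring layer $i''$. The cubes $c\pm e'$ of layer $i$ are corner cubes of that crossing, so they are guarded too.

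The cubes $c$ and $c-t$ of layer $i$ form a gate. The four black cubes are $c\pm e'$ in layer $i$, the cube $c-t$ in layer $i'$, and the cube $c$ in layer $i''$. Condition (G) holds for $c$, using the path to $c+t$. It holds for $c-t$, because the ray on that side leads to a chamber $G_k$, which contains $f_{2k+2}$.

This deals with the layers $3,\dots,2n-3$, and with the corner cubes in layers $2$ and $2n-2$.

*Ends.* At each end, include all cubes in the next three tables. The first table gives the guards of type (S).

| cube | opposite cube | cube | opposite cube |
|---|---|---|---|
| $(-2,-2,1)$ | $(-2,-1,0)$ | $(-1,-1,1)$ | $(0,0,1)$ |
| $(0,-2,1)$ | $(0,-1,0)$ | $(-1,0,1)$ | $(-1,-1,0)$ |
| $(-2,-1,1)$ | $(-1,-2,1)$ | $(-1,-2,0)$ | $(-1,-1,1)$ |
| $(0,-1,1)$ | $(-1,-2,1)$ | $(0,-1,0)$ | $(-1,0,0)$ |

The second table gives three white gates. In each of them, the first cube is adjacent to $(0,-1,0)$ or $(-1,-2,0)$, and the second one leads along a ray to a chamber. So (G) holds for both.

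| gate | black cubes at its four edges |
|---|---|
| $(0,0,0),\ (0,0,1)$ | $(1,0,0),\ (-1,0,0),\ (0,1,0),\ (0,-1,1)$ |
| $(-1,-1,0),\ (-2,-1,0)$ | $(-1,-1,1),\ (-1,-1,-1),\ (-1,0,0),\ (-2,-2,0)$ |
| $(-1,-2,1),\ (-1,-2,2)$ | $(-2,-2,1),\ (0,-2,1),\ (-1,-1,1),\ (-1,-3,2)$ |

Four black cubes $v$ remain. Each touches a cube $p\in F$ of its own spine, and is at distance 3 from a cube $q\in F$ of another spine.

| $v$ | $p$ | $q$ |
|---|---|---|
| $(1,0,0)$ | $(0,0,0)$ | $\rho(0,0,0)=(4,-1,-3)$ |
| $(0,1,0)$ | $(0,0,0)$ | $\rho^2(1,-3,1)=(-2,4,-3)$ |
| $(-1,0,0)$ | $(0,0,0)$ | $\rho^2(1,-5,0)=(-4,3,-3)$ |
| $(-1,-1,-1)$ | $(-1,-1,0)$ | $\rho^2(0,-4,-1)=(-3,2,-4)$ |

Choose a chain $p,v,v',v'',q$ of consecutively touching cubes, and include it in $F$. By Lemma 3, the cubes $v$ and $v''$ are black cubes of two different sleeves, and $v'$ lies in $G_0$. So $v'$ satisfies (K) by the first round of tubes. The cubes $v$ and $v''$ satisfy (K) by the second round.

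*The row $f_k$.* Let $h'$ be the height of the row of the special spine in layer $j^*+2$. Include the two black cubes
$$(\beta+1,-j^*-1,h^*)\quad\text{and}\quad(\beta+1,-j^*-1,h').$$
They are guarded by (S), with opposite cubes $(\beta+1,-j^*-2,h')$ and $(\beta+1,-j^*,h^*)$, respectively.

Now $f_0$ forms a gate with $(\beta+1,-j^*,h^*)$, since the four lateral neighbours of the latter cube are black cubes of $F$. The ray from $f_0$ gives (G). Finally, $f_1,\dots,f_{2m+1}$ satisfy (K). ∎

These guards persist when the jaw is built into a larger animal, because closing arcs can avoid the feet of new tubes. In $X(\gamma)$, the tip of every plug and all $r+1$ cubes of every bolt satisfy (K).

By Lemma 4, none of these cubes, and none of the cubes in the sets $F$ of the jaws, is ever flipped. We call them *frozen*. Since $A$ has more than one frozen black cube, it cannot be transformed to a single cube.

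### 4.3 Plays of the puzzle

**Lemma 6.** *In a play from the home position, the runners stay on their tracks and all other pieces stay in their footprints. The plays from home to home read exactly the pairs of words in $H$.*

*Proof.* Consider the first slide that violates the first claim. Up to this moment all kernels are covered. A door, hub or pillar would have to cross a wall, and so would a link moving sideways. A link moving lengthwise would enter the kernel of its neighbour. A runner would cross a wall or enter the kernel of a door. So there is no such slide.

A runner in a zone forces its door to be open. An open door pushes each of its wires, link by link, and thereby closes the door at the other end. At a crossing, the two coordinates of the hub serve the two wires independently. Hence the runners always occupy an allowed pair of zones.

Conversely, a runner can make every step that keeps the pair allowed. Keep only the doors of occupied zones open. When a new zone is to be entered, all wires from its door end at closed doors. Shift these wires away, starting at their far ends. Then open the door, make the step, and close the old door. When the runners are back home, the wires can be reset in the same way.

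The allowed pairs form the union of the simply connected sets $\Theta_u\times u$ and $v\times\Theta_v$. Two such sets are disjoint, or they meet in a rectangle $v\times u$. Their incidence graph consists of one cycle
$$u_0,\ v_1,\ u_1,\ \dots,\ v_\ell,\ u_\ell$$
for each generator $(h',h'')$ of $H$, and these cycles share only the edge $v_0u_0$. Going around such a cycle reads $(h',h'')$. So closed walks read exactly the elements of $H$. ∎

We also need to handle small overlaps. Let $N$ be the number of pieces and let $\varepsilon<1/(20N)$. In an *approximate position*, the pieces have real coordinates. Any two pieces, and any piece and wall, are separated in the $x$- or $y$-direction up to an overlap of $\varepsilon$.

Choose a threshold $\theta\in(\varepsilon,1-\varepsilon)$ at distance more than $\varepsilon$ from all corner coordinates modulo 1. Round each coordinate down or up according to whether its fractional part is below or above $\theta$.

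**Lemma 7.** *Every such rounding is a legal position. Along a continuous path of approximate positions, all roundings are joined by a play that follows the path within distance 1.*

*Proof.* An inequality $x'-x\ge k-\varepsilon$ with integer $k$ becomes $x'-x\ge k$ after rounding. The same holds for the inequalities with walls.

Raising the threshold decreases some rounded coordinates by one. Make these slides from left to right, and then from bottom to top. Every separating inequality stays valid, so this is a play.

A threshold remains valid for a short time, during which the rounding is constant. The claim follows by compactness. ∎

### 4.4 From a play to a transformation

**Lemma 8.** *If $\gamma$ and $\gamma'$ are homotopic in $\mathcal C$ with fixed ends, then $X(\gamma)$ can be transformed to $X(\gamma')$.*

*Proof.* We first realize two operations by moves:

- shifting one box of a core sideways by one cube, its offsets from the neighbouring boxes staying at most 1 in each coordinate;
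- raising or lowering a bar by one cube.

Each ball $D$ of the rope has to become a ball $D'$. We first grow these balls to $D\cup D'$, starting with the outermost one. Then we shrink them to $D'$, starting with the innermost one. In this order, a flipped cube touches only the sphere being changed. Shrinking is the reverse of growing from $D'$, so it suffices to describe growth.

The new cubes complete a rectangle in one layer, and each has an old cube behind it. The old cubes near this rectangle in its layer form at most two rectangles of the same width. These overlap it at its opposite ends and are shifted sideways by at most one.

Fill the rectangle lengthwise, line by line, leaving its two outer lines to the end. Then every new cube meets the ball in its back face and some of its side faces. This is a disk, so each flip is a move.

Now we can append a copy of the top placement to $\gamma_0,\dots,\gamma_n$ by pushing the bars outwards. By shifting entries one at a time, we can then duplicate any entry. Hence we can insert further samples, and the choice of sampling does not matter.

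Finally, sample the homotopy on a fine grid. We pass from each row of the grid to the next by changing one entry at a time. Rounded values in one grid square differ by at most 1, and gaps stay at least 6. So only the operations above are needed. ∎

Suppose that $g\in H$, and take a play from home to home that reads $g$. We perform it in section 0, one cube at a time, duplicating the entry $\gamma_0$ before each shift. This transforms $A$ to $X(\delta\eta)$, where $\eta$ is the loop of placements given by the play.

The centres of different pieces move in disjoint ranges, and these ranges avoid the posts. For pieces other than the runners, the ranges are contractible. Hence $\eta$ is homotopic to $\beta_g$ as a loop of points. By Lemma 8, $A$ can be transformed to $B_g$.

### 4.5 From a transformation to a play

Suppose that $A$ can be transformed to $B_g$. We show that $g\in H$.

**Ropes stay thick.** The route from a socket to the rest of its jaw passes through a frozen gate, where the ray of $G^*$ starts. For each valve, delete this gate from its colour graph, and call the resulting components *labels*. In $A$ the labels are:

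- the outside, of depth 0;
- the cubes of depth 1 of all ropes together;
- for each rope and each $d\ge2$, its cubes of depth $d$.

Each label also includes the parts of jaws and tubes attached to it. The labels form a tree, and face-adjacent cubes of opposite colours have adjacent labels.

This persists under moves. The deleted edges are bridges, so a flip neither merges nor splits labels. A flipped cube exchanges its label for an adjacent one, and all its face neighbours carry one of these two labels.

In an animal, each colour is face-connected within every $2\times2\times2$ box. So away from the deleted gates, touching cubes have equal or adjacent labels. The deleted gates are far from the plane $z=0$. Hence near this plane, the distance between two cubes is at least the distance of their labels.

From now on, *core* means the label of greatest depth in the rope of a piece. Near the plane $z=0$, the following holds at all times.

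> $(*)$ The cores of ropes with $r$ and $r'$ spheres are at distance at least $r+r'-2$. A core with $r$ spheres is at distance at least $r-1$ from the frozen cubes of the pins and of the outer jaws of the bolts.

**Following the ropes.** In each core of $A$, take the central arc between the two innermost cubes of its bolts, with a detour around the jaws. Before a cube leaves the core, push the arc out of it, through the disk in which the cube meets the rest of its colour. This gives an isotopy of arcs $\alpha_j(t)$, $0\le t\le1$, with fixed ends. We take it in general position with respect to the plane $z=0$.

By $(*)$, the arcs never meet $\partial Q$. The points of $\alpha_j(t)$ in $Q$, taken over all times $t$, therefore form a compact 1-manifold with boundary only at $t=0$ and $t=1$. There is exactly one such point at $t=0$. So its component is a path that ends at $t=1$, although time need not be monotone along it.

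We use the mountain climbing theorem [4, 12]. It says that if $f_1,f_2\colon[0,1]\to[0,1]$ are PL maps fixing 0 and 1, then $f_1\phi_1=f_2\phi_2$ for some PL maps $\phi_1,\phi_2$ of the same kind. Apply it repeatedly to the time functions of our paths. We obtain a common time $t(s)$ running from 0 to 1, and points
$$p_j(s)\in\alpha_j(t(s))\cap Q$$
that move continuously, also as points of their arcs.

By $(*)$, the points $p_j(s)$ are the centres of an approximate position with $\varepsilon=O(1/\Lambda)$. At $s=0$ and $s=1$, they are within $O(1)$ of their home centres. For large $\Lambda$, Lemmas 6 and 7 show that the runners read a pair
$$(g_1',g_2')\in H.$$
It remains to prove that $g_i'=g_i$.

**A fixed region avoided by the pillars.** Close up each $\alpha_j(t)$ by the vertical segment between its ends. This segment runs through frozen cubes of the bolts, and otherwise stays within $O(1)$ of the outer jaws. So by $(*)$ no arc ever crosses it.

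The four pillars thus give an isotopy of links $P(t)$. The link $P(0)$ is the double of a trivial tangle, so it is an unlink. The complement $M$ of $P(t)$ in $\mathbb R^3\times[0,1]$ is homeomorphic to $(\mathbb R^3\setminus P(0))\times[0,1]$. In particular, $\pi_1(M)$ is free.

We claim that $P(t)$ meets $Q$ only near the home centres of the pillars. Suppose that the arc of a pillar meets $Q$ at a point $p$ at time $t$. Choose $s$ with $t(s)=t$. Round the position $(p_j(s))_j$ together with an extra $2\times2$ square centred at $p$.

By $(*)$ and Lemma 6, the rounded extra square contains no wall in its interior and no kernel cell of another piece. Now consider the cells outside the kernels, joined across segments that are not walls. They form the tracks, single rows and the rings of the hubs, so they contain no 4-cycle. Hence the extra square meets the footprint of its own pillar. As it contains no wall, it equals this footprint. This proves the claim.

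Let $Z$ be $Q$ with these four neighbourhoods of the pillars removed, together with $\tau_1$ and $\tau_2$. The parts of $\tau_i$ outside $Q$ stay within $\Lambda/2+O(1)$ of the pins, whereas a pillar has $r=\Lambda-O(1)$. So $Z$ is disjoint from $P(t)$ at all times, and $Z\times[0,1]\subset M$.

The loops $a$ and $b$ of track $i$ lie in $Z$. Each of them links exactly one component of $P(0)$, once, and these two components are different. Their classes in the free group $\pi_1(M)$ therefore generate a free subgroup that is not cyclic, and so they form a basis of it. Thus $F_2$ embeds in $\pi_1(M)$.

**Reading the record.** For runner $i$, consider the following path. It starts at the centre of the twin, goes up the vertical segment, and follows the arc $\alpha_i(t(s))$ to the point $p_i(s)$. As $s$ varies, these paths form a homotopy in $M$. Their endpoint moves in $Z\times[0,1]$ and reads $g_i'$.

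For $s=0$, the path is homotopic to $\tau_i$, by the choice of $\delta$. For $s=1$, it lies in the rope of runner $i$ in $B_g$, apart from its initial segment. We can straighten it there to the central line, while $P(1)$ lies in the ropes of the pillars and their closing segments. By the choice of $\beta_g$, it is then homotopic to $\tau_i$ followed by the loop $g_i$.

Hence $g_i=g_i'$ in $\pi_1(M)$, and therefore also in $F_2$. So $g\in H$.

We have shown that $A$ can be transformed to $B_g$ if and only if $g\in H$. Since membership in $H$ is undecidable, this completes the proof of Theorem 1. ∎
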